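\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Lb}{\underline{L}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omb}{\underline{\omega}}
\newcommand{\hb}{\underline{h}}
\newcommand{\mub}{\underline{\mu}}
\newcommand{\ps}{\slashed{p}}
\newcommand{\ns}{\slashed{\nabla}}
\newcommand{\no}{\mathring{\nabla}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\Ts}{\mathsf{T}}
\newcommand{\Xs}{\mathsf{X}}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lo}{\mathcal{O}}
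\newcommand{\Lie}{\mathcal{L}}
\newcommand{\qq}{\langle q\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hor}{Hor}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\title{Stability of the Kerr Cauchy Horizon and Mass Inflation\\ for the Einstein--Vlasov System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the Einstein--Vlasov system inside a rotating black hole, for massive or massless particles and without symmetry. Data are posed on a spacelike cylinder in the interior. They are close to Kerr and approach it at an integrable rate. We prove that the development ends at a Cauchy horizon across which the metric extends continuously, and that for two-ended data the whole bifurcate horizon persists. This extends the vacuum theorem of Dafermos and Luk to collisionless matter. The result holds for every nondegenerate bifurcate Killing Cauchy horizon with compact cross-section, in all dimensions at least four and for any cosmological constant. We then show that the blue-shifted particles make the horizon singular. For an open and dense set of data with polynomial tails, the Ricci curvature blows up along every timelike geodesic and, in four dimensions, the Hawking mass diverges. These developments are $C^0$-extendible but not $C^2$-extendible.
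\end{abstract}

\textit{MSC2020: 35Q83, 83C05, 83C57, 83C75.}
\tableofcontents

\section{Introduction}

This paper is about the future boundary of a rotating black hole that contains collisionless matter. Let $(\mathcal M,g)$ be a time-oriented Lorentzian manifold of dimension $n+2$, $n\geq2$. Fix a particle mass $m\geq0$ and a constant $\Lambda\in\mathbb R$. The \emph{mass shell} is
\[
\mathcal P=\{p\in T\mathcal M:\ g(p,p)=-m^2,\ p\neq0\text{ future-directed}\}.
\]
Its fibres carry the measure $d\varpi=dp^1\cdots dp^{n+1}/p^0$, written in any orthonormal frame. If $X$ denotes the geodesic spray, the \emph{Einstein--Vlasov system} for $g$ and $f:\mathcal P\to[0,\infty)$ is
\begin{equation}\label{EV}
Xf=0,\qquad \Ric-\tfrac12Rg+\Lambda g=T,\qquad T_{ab}=\int f\,p_ap_b\,d\varpi .
\end{equation}
Taking the trace gives
\begin{equation}\label{ric}
\Ric=T+\tfrac1n(2\Lambda-\tr T)g,\qquad \tr T=-m^2\int f\,d\varpi .
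\end{equation}

\subsection{Historical background}

The Kerr solution with $0<|a|<M$ extends smoothly, and not uniquely, across a Cauchy horizon inside the black hole. Penrose \cite{Pen} observed that infalling radiation is infinitely blue-shifted there, and this observation underlies the strong cosmic censorship conjecture. The effect was first analysed for null dust in spherical symmetry by Hiscock \cite{His}, Poisson--Israel \cite{PI} and Ori \cite{Ori}. They found a null boundary at which the metric stays continuous while the curvature diverges. When two opposite streams are present the Hawking mass diverges too, a phenomenon called \emph{mass inflation}. For the spherically symmetric Einstein--Maxwell--scalar field system, Dafermos \cite{D1,D2} proved continuous extendibility and a conditional form of mass inflation, and Luk--Oh \cite{LO} proved generic $C^2$-inextendibility.

Outside symmetry, Luk \cite{Luk} constructed such \emph{weak null singularities} locally in vacuum. Dafermos and Luk \cite{DL} then proved the $C^0$-stability of the Kerr Cauchy horizon in vacuum, starting from a spacelike hypersurface in the interior. Hintz's theorem on the exterior \cite{Hin} provides decay that is sufficient for their hypotheses. The singular nature of the perturbed vacuum horizon was established by Gurriaran \cite{Gur} and Luk--Sbierski \cite{LS} under lower bounds on the event horizon, and generic inextendibility near two-ended Kerr data is the subject of the preprint \cite{OAI}. All results in this paragraph concern the vacuum equations.

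\subsection{The Einstein--Vlasov system inside a black hole}

Vlasov matter is the kinetic version of the streams used by Poisson and Israel, and accreted dark matter has been proposed as a physical source of mass inflation \cite{HA}. Without symmetry, the system was studied in double null gauge by Taylor \cite{Tay} near Minkowski space, and by Athanasiou, Mondal and Yau \cite{AMY} for large data.

The work closest to ours is that of Shen, Song and Wan \cite{SSW}, which follows Song's treatment of fluids \cite{Song}. They construct weak null singularities for \eqref{EV} in a small characteristic rectangle. Their distribution function has bounded momenta in a frame that is regular at the singularity, and the Ricci curvature remains bounded. As an application, they add compactly supported matter to the interior of a spacetime of \cite{DL} and continue it along a thin slab. They point out that the picture may change once the matter is subject to the global blue shift, and they leave that problem open.

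Here we treat the interior part of that problem. The matter may be present along the whole initial cylinder, its momenta grow exponentially, and the Ricci curvature is unbounded. To our knowledge, this is the first proof of Cauchy horizon stability, or of mass inflation, without symmetry in a region where self-gravitating matter undergoes the full blue shift.

\subsection{Main Theorems}

Let $S$ be a closed connected $n$-manifold with points $\theta$, and let $\kappa>0$. We work with metrics of the form
\begin{equation}\label{metric}
g=-4\Omega^2\,du\,dv+\gamma_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu),
\end{equation}
and we write
\[
t=u+v,\qquad x=v-u,\qquad \lambda=e^{-\kappa t},\qquad \Omega=\lambda e^{\varphi},\qquad U=-e^{-2\kappa u},\qquad V=-e^{-2\kappa v}.
\]

\begin{definition}
A \textbf{reference interior} is a solution $g_0$ of \eqref{EV} with $f=0$, of the form \eqref{metric} on $\{t\geq0\}\times S$, with the following properties. The coefficients $\varphi_0,\gamma_0,b_0$ depend only on $(t,\theta)$. There are a function $\varphi_\infty$ and a Riemannian metric $\gamma_\infty$ on $S$ such that $\varphi_0-\varphi_\infty$, $\gamma_0-\gamma_\infty$ and $b_0$ are $O(\lambda^2)$, together with all their derivatives.
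\end{definition}

By Lemma \ref{killing}, every nondegenerate bifurcate Killing horizon with compact bifurcation surface bounds a reference interior. This covers the inner horizons of rotating subextremal Kerr and Kerr--(anti-)de Sitter, and nondegenerate inner horizons of Myers--Perry black holes. Here $\kappa$ is the surface gravity and the horizon is $\{UV=0\}$.

Put $\delta=\kappa/10$. A \emph{weight} is a positive function $w$ on $\mathbb R$ with
\begin{equation}\label{weight}
\int_{\mathbb R}w=1,\qquad w(x)\leq e^{\delta|x-x'|}w(x').
\end{equation}
Let $I=\mathbb R$ or $I=(x_0,\infty)$, let $\Sigma=\{t=0,\ x\in I\}\times S$, and let $(\bar g_0,k_0)$ be the data induced by $g_0$. By a \emph{data set} we mean a smooth solution $(\bar g,k,f_0)$ of the constraint equations on $\Sigma$, with $f_0\geq0$ a function on $T\Sigma$ supported in
\[
\mathcal B_\Theta=\{\Theta^{-1}\leq(m^2+|p|^2_{\bar g_0})^{1/2}\leq\Theta\}.
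\]
The constant $\Theta>1$ is arbitrary but fixed. The size of a data set is
\begin{equation}\label{size}
\ep=\sup\ w(x)^{-1}\sum_{j\leq N_0}\big(|\partial^j(\bar g-\bar g_0)|+|\partial^j(k-k_0)|+|\partial^jf_0|\big),
\end{equation}
where derivatives in position and momentum are taken with respect to $\bar g_0$.

\begin{theorem}[Stability of the Cauchy horizon]\label{main}
Given $g_0$, $m$ and $\Theta$, there are $N_0$, $C$ and $\ep_0>0$ such that the following holds for every weight and every data set with $\ep\leq\ep_0$.

\smallskip\noindent\textbf{(a) Existence up to the horizon.} The maximal future development is $\D=\{t\geq0,\ x-t\in I\}\times S$. Its metric has the form \eqref{metric}, and
\[
|\varphi-\varphi_0|+|\gamma-\gamma_0|+|b-b_0|\leq C\ep .
\]

\noindent\textbf{(b) Continuous extension.} After a smooth $u$-dependent change $\theta\mapsto\theta'$, the metric extends as a continuous Lorentzian metric across $\{V=0\}$ in the coordinates $(U,V,\theta')$. If $I=\mathbb R$, it extends across all of $\{UV=0\}$, including the bifurcation surface.
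\end{theorem}

\begin{theorem}[Singularity of the Cauchy horizon]\label{sing}
Consider a solution given by Theorem \ref{main}.

\smallskip\noindent\textbf{(a) One stream.} Fix $c_0>0$. Let $\mathcal N_j$ be the integral of $f_0$ over the part of $T\Sigma$ where $j\leq x\leq j+1$ and $\bar g(p,\partial_x)\leq-c_0$. If
\[
\limsup_{j\to\infty}e^{\kappa j/2}\mathcal N_j>0,
\]
then on every cone $\{u=\mathrm{const}\}$ in $\D$ the function $\partial_V\log\det\gamma$ fails to be square integrable up to $V=0$.

\smallskip\noindent\textbf{(b) Mass inflation.} There is $\Theta_0$, depending only on $g_0$ and $m$, with the following property. Suppose that $\Theta>\Theta_0$ and that
\begin{equation}\label{lower}
f_0\geq c_1w(x)\quad\text{on }\mathcal B_{\Theta_0},\qquad\text{for some }c_1>0 .
\end{equation}
\begin{enumerate}
\item[(i)] On every generator of every cone $\{u=\mathrm{const}\}$, we have $\partial_V\log\det\gamma\leq-c\,w(2v)/|V|$ for large $v$, with $c>0$. In particular this Christoffel symbol is not square integrable on any generator.
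\item[(ii)] If $n=2$, the Hawking mass of the surfaces $\{(u,v)\}\times S$ tends to $+\infty$ as $v\to\infty$, for each $u$.
\item[(iii)] If $I=\mathbb R$, then $\Ric(p,p)\to+\infty$ along every future-inextendible timelike geodesic with unit tangent $p$. The development has no future extension with $C^2$ metric.
\end{enumerate}
\end{theorem}

Condition \eqref{lower} is compatible with the constraints, and it is typical when the matter has polynomial tails.

\begin{theorem}[Genericity]\label{generic}
Let $I=\mathbb R$ and $\Theta>\Theta_0$. Assume that $\tr k_0$ vanishes nowhere, which holds when $\Sigma$ is close enough to the horizon. Let $s>1$, and let $w$ be the normalized multiple of $(x_*^2+x^2)^{-s/2}$, with $x_*$ sufficiently large. Among the data sets with $\ep<\ep_0$, those satisfying \eqref{lower} are open and dense in the norm \eqref{size}.
\end{theorem}

In this class of data, therefore, the $C^0$ form of strong cosmic censorship fails and the $C^2$ form holds.

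\begin{remark}
Suppose that $\langle x\rangle^{1/2+a}$ times the perturbation is small in a Sobolev space of high order, for some $a>0$. This is the type of decay assumed in \cite{DL}. The local $C^{N_0}$ norms are then integrable in $x$ by the Cauchy--Schwarz inequality, and their convolution with $e^{-\delta|x|}$ is a multiple of a weight. So Theorem \ref{main} applies. If the Sobolev norm is only finite, the theorem applies on $(x_0,\infty)$ for large $x_0$.
\end{remark}

\begin{remark}
As in \cite{DL}, the data are posed inside the black hole. We do not derive them from the exterior, whose dynamics with Vlasov matter is a separate problem. The statements on square integrability refer to our coordinates, whereas (iii) is geometric. The genericity refers to a topology that admits polynomial tails of matter.
\end{remark}

\subsection{Summary of the method}

\noindent\textbf{A lossy system that closes.} The metric coefficients satisfy a system of $1+1$ dimensional wave equations in $(u,v)$. In it, every term that loses derivatives or contains matter has a factor $\Omega^2\sim e^{-2\kappa t}$. We therefore allow the $H^N$ norm of the solution to grow like $e^{Kt}$, provided that \emph{$K$ does not depend on $N$}. By interpolation, a fixed number of lost derivatives then costs only $e^{\delta t}$, which $\Omega^2$ absorbs. This way of combining a growing high norm with a bounded low norm comes from the work on big bang singularities of Fournodavlos, Rodnianski and Speck \cite{FRS}. Here it removes the need for the renormalized curvature components of \cite{Luk,DL}.

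\medskip
\noindent\textbf{Two horizontal lifts.} The Bianchi equations contain $\nabla T$, so $f$ needs one derivative more than the curvature. Commuting $X$ with horizontal lifts provides this derivative, because derivatives of the connection then appear only through the curvature. This technique was developed in double null gauge in \cite{AMY}. The blue shift, however, concentrates the particles into two beams with energy $p^0\sim\Omega^{-1}$, and the commutator then contains the tidal term $R(p,\cdot)p$, of size $(p^0)^2$. It would give the energy inequality an exponentially growing coefficient.

We use the Levi-Civita lifts only after dividing them by $p^0$. This controls all the required components of $\nabla T$ except the angular derivatives of the energies of the two beams. For these we use the lift of a second connection, which preserves the splitting into tangent and normal spaces of $S$. Its commutator involves angular derivatives of the Ricci coefficients, which we recover by elliptic estimates of the kind introduced in \cite{CK}. Commutators that avoid the most singular curvature component also appear, in the local setting, in \cite{SSW}.

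\medskip
\noindent\textbf{Positivity.} The singularity follows from Liouville's theorem and the Raychaudhuri equation. No linear instability theory is needed.

\section{Basic setup}

\subsection{The reference interior}

\begin{lemma}\label{killing}
Let a smooth solution of \eqref{EV} with $f=0$ have a complete Killing field that vanishes on a closed connected spacelike submanifold $S$ of codimension two. Suppose that the normal bundle of $S$ is trivial and that the Killing flow acts on it by boosts, with surface gravity $\kappa>0$. Then a part of the past wedge of $S$, adjacent to the whole horizon, is a reference interior.
\end{lemma}

\begin{proof}
Choose future null normals $\ell,\underline\ell$ along $S$, and let $\mathcal H,\underline{\mathcal H}$ be the null hypersurfaces they generate. Near $S$, let $U,V$ be the optical functions such that $U=0$ and $V$ is the affine parameter on $\mathcal H$, while $V=0$ and $U$ is the affine parameter on $\underline{\mathcal H}$. Transport $\theta$ from $S$ along the generators of $\underline{\mathcal H}$, and then along those of $\{U=\mathrm{const}\}$. The metric becomes
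\[
-4\Omega_*^2\,dU\,dV+\gamma_{AB}(d\theta^A-b_*^AdU)(d\theta^B-b_*^BdU),\qquad b_*|_{V=0}=0 .
\]
The Killing flow fixes $S$ and rescales $\ell,\underline\ell$, so it acts by $(U,V,\theta)\mapsto(e^{\kappa s}U,e^{-\kappa s}V,\theta)$. Thus $\Omega_*$, $\gamma$ and $b_*/V$ are smooth and invariant. Restricting them to a fixed small $U<0$ shows that they are smooth functions of $(UV,\theta)$ for $U,V\leq0$ and $UV$ small. Use the flow to extend the coordinates, and dilate them so that they cover $UV\leq1$. In the variables $u,v$ we have $UV=\lambda^2$, $e^{\varphi_0}=2\kappa\Omega_*$ and $b_0=-2\kappa\lambda^2\,b_*/V$.
\end{proof}

\subsection{The double null gauge and the Ricci coefficients}

Given a data set, put $u=-x/2$ and $v=x/2$ on $\Sigma$. Extend $u,v$ as optical functions, and keep $\theta$ constant along the generators of $\{u=\mathrm{const}\}$. Then $g$ has the form \eqref{metric}. Define
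\[
L=\partial_v,\quad \Lb=\partial_u+b,\quad e_4=\Omega^{-1}L,\quad e_3=\Omega^{-1}\Lb,\quad e_0=\tfrac12(e_4+e_3),\quad e_1=\tfrac12(e_4-e_3).
\]
Capital indices refer to $TS$. We decompose all tensors with respect to $\mathbb Re_3\oplus\mathbb Re_4\oplus TS$, so that their components are tensor fields on $S$ depending on $(u,v)$. Let $\ns$ and $\no$ be the Levi-Civita connections of $\gamma$ and $\gamma_\infty$, and set
\[
D_4=\partial_v,\qquad D_3=\partial_u+\no_b,\qquad D_A=\Omega\no_A .
\]
The Ricci coefficients are
\[
\chi=\tfrac12\Lie_L\gamma,\quad\chib=\tfrac12\Lie_{\Lb}\gamma,\quad\omega=L\log\Omega,\quad\omb=\Lb\log\Omega,\quad\eta=\ns\varphi+\zeta,\quad\etab=\ns\varphi-\zeta,
\]
where $\zeta$ is defined by $\partial_vb=-4\Omega^2\zeta^\sharp$. We also put $h=\Omega\eta$ and $\hb=\Omega\etab$. For $Y,Y'$ tangent to $S$, the Koszul formula gives
\begin{equation}\label{table}
\begin{gathered}
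\Omega\nabla_4e_4=\omega e_4,\qquad\Omega\nabla_3e_4=2h^\sharp-\omb e_4,\qquad\Omega\nabla_Ye_4=\chi Y-\tfrac12(h-\hb)(Y)e_4,\\
\Omega\nabla_4Y=D_4Y+\chi Y+\hb(Y)e_4,\qquad\Omega\nabla_3Y=D_3Y-\no_Yb+\chib Y+h(Y)e_3,\\
\Omega\nabla_{Y'}Y=\Omega\ns_{Y'}Y+\tfrac12\chi(Y',Y)e_3+\tfrac12\chib(Y',Y)e_4 .
\end{gathered}
\end{equation}
The formulae for $\nabla e_3$ are the \emph{conjugates} of the first line, obtained by exchanging $3$ with $4$ and barred with unbarred quantities. Let
\[
W=\big(\varphi,\ \gamma,\ b,\ \no b,\ \Omega\no\gamma,\ \chi,\ \chib,\ \omega,\ \omb,\ h,\ \hb\big).
\]
The letter $\Gamma$ denotes any linear combination of the last eight entries, and $*$ denotes a contraction. In both cases the coefficients may involve $\gamma^{\pm1}$, and numerical factors are suppressed. By \eqref{table}, $\Omega\nabla_a=D_a+\Gamma$ on components. Also $D_a\log\Omega=\Gamma$ and $D_a\gamma=\Gamma$.

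\subsection{The structure equations}

Write $R(X_1,X_2,X_3,X_4)=g([\nabla_{X_1},\nabla_{X_2}]X_3-\nabla_{[X_1,X_2]}X_3,X_4)$. Computing the curvature from \eqref{table} gives the following equations and their conjugates (compare \cite[Chapter 1]{Chr}):
\begin{align}
\Lie_L\chi(Y,Y')&=\gamma(\chi Y,\chi Y')+2\omega\chi(Y,Y')+R(L,Y,L,Y'),\label{s1}\\
\Lie_{\Lb}\chi(Y,Y')&=\gamma(\chi Y,\chib Y')+2\Omega^2(\ns\eta+\eta\otimes\eta)(Y,Y')+R(\Lb,Y,L,Y'),\label{s2}\\
\Lie_L\eta(Y)&=\etab(\chi Y)+\tfrac12\Omega^{-2}R(L,Y,L,\Lb),\label{s3}\\
\Lb\omega&=\Omega^2(2\eta\cdot\etab-|\etab|^2)+\tfrac14\Omega^{-2}R(L,\Lb,L,\Lb),\label{s4}\\
\ns_A\chi_{BC}-\ns_B\chi_{AC}&=\etab_A\chi_{BC}-\etab_B\chi_{AC}+R(e_A,e_B,L,e_C),\label{s5}\\
R_{ABCD}&=\slashed R_{ABCD}+\Omega^{-2}\chi*\chib .\label{s6}
\end{align}
Here $\slashed R$ is the curvature of $\gamma$. The trace of \eqref{s1} is the Raychaudhuri equation
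\begin{equation}\label{ray}
L(\Omega^{-2}\tr\chi)=-\Omega^{-2}\big(|\chi|^2+T(L,L)\big).
\end{equation}
Consider the symmetric part of the curvature term in \eqref{s2}, and the curvature terms in \eqref{s3} and \eqref{s4}. By the definition of the Ricci tensor, they are determined by $\Ric$, \eqref{s5} and \eqref{s6}. This gives the equations that we use at low order:
\begin{equation}\label{low1}
\begin{aligned}
D_3\chi&=\chi*(\chib,\no b)+\Omega^2\mathcal Q,&\qquad D_3\omega&=\chi*\chib+\Omega^2\mathcal Q,\\
D_4\chib&=\chi*\chib+\Omega^2\mathcal Q,&\qquad D_4\omb&=\chi*\chib+\Omega^2\mathcal Q,
\end{aligned}
\end{equation}
\begin{equation}\label{low2}
D_4\eta=\chi*\etab+\ns\chi+T(L,\cdot)|_{TS},\qquad D_3\etab=\chib*\eta+\no b*\etab+\ns\chib+T(\Lb,\cdot)|_{TS}.
\end{equation}
Here $\mathcal Q$ is a sum of contractions of $\ns(\eta,\etab)$, $(\eta,\etab)*(\eta,\etab)$, $\slashed R$, $\Ric_{AB}$ and $\Ric_{34}$. The components $T_{33}$ and $T_{44}$ do not occur in \eqref{low1} or \eqref{low2}.

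At top order we use the rescaled quantities
\[
\Rs=\Omega^2\,\mathrm{Riem},\qquad\Ts=\Omega^2T,\qquad\psi=(\chi,\chib,h,\hb),\qquad P=(D_A\psi),
\]
\[
\mu_a=\Omega^2D_a(\Omega^{-2}\tr\chi)\quad(a=3,A),\qquad\mub_a=\Omega^2D_a(\Omega^{-2}\tr\chib)\quad(a=4,A),
\]
and we put $\Psi=(W,\Rs,\mu,\mub)$. The definitions and \eqref{s1}, \eqref{s3}, \eqref{s4} give a transport equation for every entry of $W$:
\begin{equation}\label{Weq}
\begin{gathered}
D_4\varphi=\omega+\kappa,\quad D_4\gamma=2\chi,\quad D_4b=2\Omega(\hb-h)^\sharp,\quad D_4(\no b),\ D_4(\Omega\no\gamma)=P+\Gamma*\Gamma,\\
D_4\chi,\ D_3\chib,\ D_4h,\ D_3\hb,\ D_3\omega,\ D_4\omb=\Rs+\Gamma*\Gamma .
\end{gathered}
\end{equation}

Let $\partial$ denote $\partial_x$ or $\no$. A subscript $0$ marks a quantity computed for $g_0$, and a tilde marks the difference from it, as in $\wt\chi=\chi-\chi_0$.

\begin{lemma}\label{algebraic}
Let $Z=(\varphi,\gamma,b,\chi,\chib,\omega,\omb,h,\hb)$. Then $\Psi$ and $P$ are smooth functions of $\lambda$, $\theta$, $\partial^{\leq2}Z$ and $\Ts$. On $\Sigma$, $Z$ is a smooth function of $\bar g$, $\partial\bar g$ and $k$. Moreover $\Psi_0-\Psi_\infty$ and $P_0$ are $O(\lambda)$ with all derivatives. Here $\Psi_\infty$ has the entries $\varphi_\infty$, $\gamma_\infty$ and $\omega=\omb=-\kappa$, and all its other entries vanish.
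\end{lemma}

\begin{proof}
Equations \eqref{low1}, \eqref{low2} and \eqref{ric} express $D_3\chi$, $D_4\chib$, $D_3\omega$, $D_4\omb$, $D_4h$ and $D_3\hb$ in this way. Since $D_4-D_3=2\partial_x-\no_b$, the same holds for $D_4\chi$ and $D_3\chib$. Now \eqref{s1}--\eqref{s6} and the first Bianchi identity determine all components of $\Rs$.

On $\Sigma$ we have $\bar g=\Omega^2dx^2+\gamma(d\theta+\frac12b\,dx,d\theta+\frac12b\,dx)$, which determines $\varphi,\gamma,b$. The tensors $\Omega^{-1}\chi,\Omega^{-1}\chib$ are the null second fundamental forms of the level sets of $x$. With $k=g(\nabla e_0,\cdot)$, we also have $\zeta=-k(e_1,\cdot)$, $\omega+\omb=2\Omega k(e_1,e_1)$ and $\omega-\omb=2e_1\Omega$.

Finally, $\chi_0,\chib_0,\omega_0+\kappa,\omb_0+\kappa$ are $O(\lambda^2)$ and $\eta_0,\etab_0$ are $O(1)$, with all derivatives. This gives the last assertion.
\end{proof}

\subsection{Coordinates on the mass shell}

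Write $p=p^0e_0+qe_1+\ps=p^3e_3+p^4e_4+\ps$, with $\ps\in TS$. Then
\[
M^2:=m^2+|\ps|_\gamma^2=4p^3p^4,\qquad p^0=p^3+p^4=(M^2+q^2)^{1/2},\qquad q=p^4-p^3 .
\]
We use $\ps$ and $z=\operatorname{arcsinh}q$ as fibre coordinates, so that $\qq=\cosh z$. The symbol $\partial_p$ denotes $\partial_z$ or $\partial_{\ps}$. On $\mathcal P$, the operator $\no$ acts by its horizontal lift to $TS$, and $\partial$ also includes $\partial_p$. The fibre measure is $d\ps\,dq/p^0=d\ps\,dp^3/p^3=d\ps\,dp^4/p^4$, where $d\ps$ is the volume element of $\gamma$.

The field $\Xs=\Omega X/p^0$ satisfies $\Xs t=1$. We denote it by a dot along trajectories. By \eqref{table},
\begin{equation}\label{spray}
\Xs=\dot uD_3+\dot vD_4+\frac{\ps^A}{p^0}D_A+\frac{\dot q}{\qq}\partial_z-\mathcal A^B\partial_{\ps^B},\qquad\dot u=\frac{p^3}{p^0},\quad\dot v=\frac{p^4}{p^0},\quad\dot x=\frac q{p^0},
\end{equation}
where
\begin{align*}
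\dot q&=-\omega p^4+\omb p^3+\big(\tfrac12(h-\hb)+\dot uh-\dot v\hb\big)(\ps)+\frac{(\chi-\chib)(\ps,\ps)}{2p^0},\\
\mathcal A&=2\dot v\,\chi\ps+\dot u\,(2\chib\ps-\no_{\ps}b)+\frac{2p^3p^4(h+\hb)^\sharp+\Omega(\ns-\no)_{\ps}\ps}{p^0}.
\end{align*}

\subsection{Norms}

We work on compact regions
\[
\D_{J,t_*}=\{0\leq t\leq t_*,\ [x-t,x+t]\subset J\}\times S,
\]
where $J\subset I$ is a compact interval with $|J|\geq2t_*+1$. These regions exhaust $\D$. Their time slices have length at least one, so Sobolev inequalities hold uniformly on unit cells. Fix $x'\in\mathbb R$. On a time slice, set
\[
\|Y\|_N^2=\sum_{|\alpha|\leq N}\int e^{-2\kappa|x-x'|}|\partial^\alpha Y|^2\,dx\,d\theta
\]
for tensors on spacetime. For tensors on $\mathcal P$, set
\[
\|F\|_N^2=\sum_{|\alpha|\leq N}\nu^{2j(\alpha)}\int e^{-2\kappa|x-x'|}|\partial^\alpha F|^2\,\lambda\,dq\,d\ps\,dx\,d\theta .
\]
Here $j(\alpha)$ is the number of momentum derivatives, and $\nu=\nu(N)\in(0,1)$ is chosen in Proposition \ref{Fenergy}. Pointwise norms and volume elements in these definitions are those of $\gamma_\infty$. We take $N_0=N+3$.

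\section{Preliminary estimates}

\subsection{Bootstrap assumptions}

Put $w_+=w(x+t)=w(2v)$ and $w_-=w(x-t)=w(-2u)$. By \eqref{weight}, $w$ is bounded by $\delta/2$, and $w_\pm/w(x)$ lies between $e^{-\delta t}$ and $e^{\delta t}$. Define
\[
\Lo=\sup_{\D_{J,t_*}}\Big(w_+^{-1}|\partial^{\leq3}(\wt\chi,\wt\omega)|+w_-^{-1}|\partial^{\leq3}(\wt\chib,\wt\omb)|\Big).
\]
We assume that a smooth solution exists on $\D_{J,t_*}$ and satisfies
\begin{equation}\label{BA}
\Lo\leq\ep_1,\qquad|\partial^{\leq3}\wt b|\leq\ep_1w_-,\qquad|\partial^{\leq3}(\wt h,\wt\hb)|\leq\ep_1\lambda^{1/2},
\end{equation}
where $\ep\leq\ep_1\ll1$. The parameters are chosen in the order $K,N,\nu,\ep_1,\ep_0$.

The letter $K$ denotes constants that depend only on $g_0,m,\Theta$. Constants $C$, and those implicit in $\lesssim$, may also depend on $N$ and $\nu$, except in Sections \ref{secmom} and \ref{secf}. No constant depends on $J,t_*,x',w,\ep$ or $\ep_1$.

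Integrating $\partial_v\wt\varphi=\wt\omega$ and $\partial_v\wt\gamma=2\wt\chi$ from $\Sigma$ gives
\begin{equation}\label{metricbound}
|\partial^{\leq3}(\wt\varphi,\wt\gamma)|\leq K(\ep+\Lo)\min\{1,e^{2\delta t}w(x)\}.
\end{equation}
In particular, $\Omega$ is comparable to $\lambda$, and $\gamma$ to $\gamma_\infty$.

\subsection{The momentum components and the support of $f$}\label{secmom}

Along any future-directed causal geodesic we have $\dot u,\dot v\geq0$. Hence the function
\[
\iota=\lambda^{1/2}+\dot u\,w_-+\dot v\,w_+
\]
satisfies $\int\iota\,dt\leq1+2/\kappa$.

\begin{proposition}\label{momenta}
Assume \eqref{BA}.
\begin{enumerate}
\item[(i)] Along any future-directed causal geodesic, $Q=(M^2+(\Omega p^0)^2)^{1/2}$ changes at most by a factor that depends only on $g_0$. Here $M$ is computed with the mass of that geodesic.
\item[(ii)] On $\supp f$ we have $|\ps|\lesssim1$, $1\lesssim p^0\lesssim\lambda^{-1}$ and $\qq^{-2}\lesssim\dot u\dot v+\lambda^2$.
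\item[(iii)] If a trajectory with $Q\lesssim1$ has $\Omega p^4=E>0$ at time $t$, then $u(t)-u(0)\leq C+\kappa^{-1}|\log E|$. The conjugate statement also holds.
\end{enumerate}
\end{proposition}

\begin{proof}
From \eqref{table},
\begin{align*}
\frac{d}{dt}M^2&=-2\dot v\,\chi(\ps,\ps)-2\dot u\,\chib(\ps,\ps)-\frac{M^2}{p^0}(h+\hb)(\ps),\\
\frac{d}{dt}(\Omega p^4)&=\frac\Omega{p^0}\Big(\tfrac12\omb M^2+p^4(h-\hb)(\ps)-\tfrac12\chib(\ps,\ps)\Big).
\end{align*}
Since $|\ps|\leq M\leq p^0$, it follows that
\begin{equation}\label{ode}
\Big|\frac{d}{dt}M^2\Big|\lesssim\iota M^2,\qquad\Big|\frac d{dt}(\Omega p^a)\Big|\lesssim\lambda M+\lambda^{1/2}\Omega p^a\quad(a=3,4).
\end{equation}
Thus $|dQ^2/dt|\lesssim\iota Q^2$, which proves (i). On $\supp f$ we therefore have $Q\approx1$. Assertion (ii) follows from this and from $Q^2/(p^0)^2=4\dot u\dot v+\Omega^2$.

For (iii), define $t_E$ by $\lambda(t_E)=cE$, with $c$ small. If $t>t_E$, then integrating \eqref{ode} backwards gives $\Omega p^4\gtrsim E$ on $[t_E,t]$. There $\dot u\leq M^2/(2p^4)^2\lesssim\lambda^2/E^2$, whose integral is bounded. On $[0,t_E]$ we use $\dot u\leq1$.
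\end{proof}

A \emph{symbol} is a tensorial expression in $\gamma,\gamma_\infty,z,\ps$ that is smooth, with all derivatives bounded, on the set where $|\ps|\lesssim1$ and $p^0\gtrsim1$. Examples are $1/p^0$, $p^0/\qq$, $\dot u$, $\dot v$, $p^3p^4$ and $\ps$. Symbols only ever multiply functions supported in $\supp f$. We may therefore cut them off, by a fixed function of $z$ and $|\ps|_{\gamma_\infty}$, outside a neighbourhood of that set.

\subsection{Low-order derivatives of $f$}\label{secf}

\begin{proposition}\label{flow}
Assume \eqref{BA}. Then $f\leq\ep e^{\delta t}w(x)$ and $|\partial^{\leq2}f|\lesssim\ep$.
\end{proposition}

\begin{proof}
The first bound holds because $f$ is constant along trajectories and $|\dot x|\leq1$. For the second, write \eqref{spray} as
\[
\Xs=\partial_t+\dot x\,\partial_x+\kappa\tanh z\,\partial_z+\mathfrak e\cdot(\no,\partial_p).
\]
Each term of $\mathfrak e$ is a symbol times one of
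\[
\dot u\,(b,\no b,\chib,\omb+\kappa),\qquad\dot v\,(\chi,\omega+\kappa),\qquad\qq^{-2}(\chi,\chib),\qquad(\Omega,h,\hb,\Omega\no\gamma).
\]
Put $\sigma=\sech^2z=\qq^{-2}$. We have $\dot x=\tanh z\,(1+(M^2-1)\sigma)^{-1/2}$. Hence the derivatives of $\dot x$, $\dot u$ and $\dot v$ of order one or two are $O(\sigma)$. They are $O(\sigma|\tanh z|)$ if no $\partial_z$ is applied. By \eqref{BA} and Proposition \ref{momenta}(ii), $|\partial^{\leq2}\mathfrak e|\lesssim\iota$ on $\supp f$.

Along a trajectory, $\frac d{dt}|\tanh z|\geq\kappa\sigma|\tanh z|-C\iota$ almost everywhere. So $\iota'=\iota+\sigma|\tanh z|$ also has bounded integral.

Let $|\alpha|\leq2$, and let $j_z(\alpha)$ be the number of $z$-derivatives in $\partial^\alpha$. Commuting with $\Xs f=0$ gives
\[
\big|\Xs\partial^\alpha f+j_z(\alpha)\kappa\sigma\,\partial^\alpha f\big|\lesssim\sigma\sum_{\substack{|\beta|\leq2\\ j_z(\beta)<j_z(\alpha)}}|\partial^\beta f|+\iota'\,|\partial^{\leq2}f| .
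\]
The first sum is absent when $j_z(\alpha)=0$. Otherwise the damping controls it, since
\[
\int_0^t\sigma(s)\exp\Big(-\kappa\int_s^t\sigma\Big)ds\leq\kappa^{-1}.
\]
Let $H(t)$ be the supremum of $|\partial^{\leq2}f|$ on the trajectory up to time $t$. Induction on $j_z$ gives $H(t)\lesssim H(0)+\int_0^t\iota'H$. Gr\"onwall's inequality finishes the proof.
\end{proof}

The support of $f$ has bounded measure for $\lambda\,dq\,d\ps$, and $\lambda p^0\lesssim1$ there. Hence $|\partial^{\leq1}\Ts|\lesssim\ep$. Together with Lemma \ref{algebraic}, \eqref{BA} and \eqref{metricbound}, this gives
\begin{equation}\label{small}
|\partial^{\leq1}(\wt\Psi,\wt P)|\lesssim\ep_1 .
\end{equation}

\subsection{Product estimates}

On a unit cell in spacetime or in phase space, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{moser}
\|\partial^\alpha A\,\partial^\beta B\|_{L^2}\lesssim\|A\|_{L^\infty}\|B\|_{H^N}+\|B\|_{L^\infty}\|A\|_{H^N},\qquad|\alpha|+|\beta|\leq N .
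\end{equation}
The usual estimates for commutators and compositions follow. The weights in our norms vary by a bounded factor on each cell, so these estimates can be summed. When one factor does not depend on $p$, we also use that the cells meeting $\supp f$ have bounded total measure for $\lambda\,dq\,d\ps$.

\begin{lemma}\label{tame}
Assume \eqref{BA}. Let $\mathcal F$ be a fixed polynomial contraction of $\Omega$, $\gamma^{-1}$, $P$ and the entries of $\Psi$ other than $\varphi$. Then
\[
\|\wt{\mathcal F}\|_N\leq\big(K+C(\lambda+\ep_1)\big)\big(\|\wt\Psi\|_N+\|\wt P\|_N\big).
\]
If $\mathcal F$ does not involve $P$ and vanishes at $(\lambda,\Psi)=(0,\Psi_\infty)$, then for $|\alpha|\leq N$
\[
\|[\partial^\alpha,\mathcal F\no]\wt\Psi\|_0\leq C(\lambda+\ep_1)\|\wt\Psi\|_N .
\]
\end{lemma}

\begin{proof}
Write $\wt{\mathcal F}$ as the linearization of $\mathcal F$ at $(\lambda,\Psi,P)=(0,\Psi_\infty,0)$, applied to $(\wt\Psi,\wt P)$, plus a remainder. The linearization is built from $\gamma_\infty$ and $\kappa$. It therefore commutes with $\partial^\alpha$, and it contributes $K$. By Lemma \ref{algebraic}, the remainder consists of terms that are linear in $(\wt\Psi,\wt P)$ with coefficients $O(\lambda)$ in $C^N$, and of terms that are at least quadratic. Both kinds are handled by \eqref{small} and \eqref{moser}. For the commutator, write $\mathcal F=\mathcal F_0+\wt{\mathcal F}$, where $\mathcal F_0=O(\lambda)$ in $C^N$, and argue in the same way.
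\end{proof}

\section{Construction of initial data}

\begin{proof}[Proof of Theorem \ref{generic}]
First, $\Omega_0\tr k_0=\frac12(\omega_0+\omb_0+\tr\chi_0+\tr\chib_0)$ tends to $-\kappa$ as $t\to\infty$. So the hypothesis on $\tr k_0$ holds after a translation in $t$. Next, $|w'|\leq sw/(2x_*)$, and every derivative of $w$ is bounded by a multiple of $w$. In particular $w$ is a weight for large $x_*$. Condition \eqref{lower} is clearly open.

To prove density, take a data set with $\ep<\ep_0$. Keep $\bar g$, and replace $k$ by $k+\tau\bar g$, where $\tau=\pm\ep'w(x)$ has the sign of $\tr k_0$. The constraints determine the energy density $\rho$ and the momentum density $\mathfrak j$ from $(\bar g,k)$. These change by
\[
\Delta\rho=n\tau\tr k+\tfrac12n(n+1)\tau^2,\qquad\Delta\mathfrak j=\pm n\,d\tau .
\]
For small $\ep_0$ and $\ep'$ we have $\Delta\rho\approx\ep'w$ and $|\Delta\mathfrak j|\lesssim\ep'sw/x_*$.

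Let $\varsigma(p)\geq0$ be a smooth function of $|p|^2_{\bar g_0}$ that is supported in $\mathcal B_\Theta$ and equals $1$ on $\mathcal B_{\Theta_0}$. Add to $f_0$ the function $f_1=\varsigma(p)(a+\ell(p))$, where $a$ is a function and $\ell$ a one-form on $\Sigma$. Since $\varsigma$ is even, the energy density of $f_1$ is a positive multiple of $a$, and its momentum density is an invertible linear function of $\ell$. We can therefore match $\Delta\rho$ and $\Delta\mathfrak j$, with $a\approx\ep'w$ and $|\ell|\lesssim\ep'sw/x_*$.

For large $x_*$ we get $f_1\geq\frac12a\varsigma$. The new data satisfy the constraints and \eqref{lower}, and they differ from the old data by $O(\ep')$ in the norm \eqref{size}.
\end{proof}

\section{Low-order estimates for the Ricci coefficients}

In this section we improve \eqref{BA}, assuming a top-order bound that is proved in Section \ref{energy}.

\begin{proposition}\label{lowprop}
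Assume \eqref{BA}. Suppose that for all $x'$
\begin{equation}\label{top}
\|\wt\Psi\|_N+\|f\|_N\leq C\ep e^{Kt}w(x'),
\end{equation}
where $\vartheta=5/(N-n-2)$ satisfies $0<\vartheta<1$ and $\vartheta(K+\kappa)\leq\delta$. If $\ep_1$ is small, then
\begin{equation}\label{improved}
\Lo\lesssim\ep,\qquad|\partial^{\leq4}\wt b|\lesssim\ep w_-,\qquad|\partial^{\leq5}(\wt\eta,\wt\etab)|\lesssim\ep e^{4\delta t}w(x),\qquad|\partial^{\leq3}(\wt h,\wt\hb)|\lesssim\ep\lambda^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: interpolation.} Let $Y$ be one of $\wt\varphi,\wt\gamma,\wt\chi,\wt\chib,\wt\omega,\wt\omb,\wt\eta,\wt\etab,f$. By \eqref{top} and Sobolev embedding on cells, the derivatives of $Y$ up to order $N-n-2$ are $O(\ep e^{(K+\kappa)t}w(x))$. The extra $\kappa$ accounts for $\eta=h/\Omega$ and for the factor $\lambda$ in the norm of $f$. Interpolating with the supremum norm, we obtain for $A\geq\ep$ and $a\geq0$
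\begin{equation}\label{interp}
|Y|\lesssim Ae^{at}w(x)\quad\Longrightarrow\quad|\partial^{\leq5}Y|\lesssim A^{1-\vartheta}\ep^\vartheta e^{(a+\delta)t}w(x).
\end{equation}
Put $A_1=(\Lo+\ep)^{1-\vartheta}\ep^\vartheta$, so that $\ep\leq A_1\leq\Lo+\ep$. By \eqref{metricbound}, the definition of $\Lo$ and Proposition \ref{flow},
\begin{equation}\label{i1}
|\partial^{\leq5}(\wt\varphi,\wt\gamma,\wt\chi,\wt\chib,\wt\omega,\wt\omb)|\lesssim A_1e^{3\delta t}w(x),\qquad|\partial^{\leq5}f|\lesssim\ep e^{2\delta t}w(x).
\end{equation}

\emph{Step 2: matter terms.} On $\supp f$ the quantities $p_Ap_B$, $p_3p_4$ and $\Omega p_4p_A/(\lambda p^0)$ are bounded, and $|q|\lesssim\lambda^{-1}$. Since $\int_{|q|\lesssim\lambda^{-1}}dq/\qq\lesssim1+t$, we get
\begin{equation}\label{i2}
|\partial^{\leq3}(T_{AB},T_{34},\tr T)|+|T(L,\cdot)|_{TS}|\lesssim\ep e^{3\delta t}w(x).
\end{equation}

\emph{Step 3: $\eta$ and $b$.} Substitute $\etab=2\ns\varphi-\eta$ in the first equation of \eqref{low2}, and subtract the reference equation. By \eqref{i1} and \eqref{i2},
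\[
|\partial_v\wt\eta|\lesssim(\lambda^2+w_+)|\wt\eta|+A_1e^{3\delta t}w(x).
\]
The coefficient is integrable in $v$. At time $s$ on the generator through $(t,x)$, the weight is at most $e^{\delta(t-s)}w(x)$. Hence $|\wt\eta|+|\wt\etab|\lesssim A_1e^{3\delta t}w(x)$, and \eqref{interp} gives
\begin{equation}\label{i3}
|\partial^{\leq5}(\wt\eta,\wt\etab)|\lesssim A_1e^{4\delta t}w(x).
\end{equation}

Now apply $\partial^{\leq4}$ to $\partial_vb=-4\Omega^2\zeta^\sharp$. By \eqref{metricbound}, each resulting product has at most two factors that are not already known to be bounded. So
\[
|\partial_v\partial^{\leq4}\wt b|\lesssim A_1\lambda^2e^{8\delta t}w(x)\lesssim A_1\lambda w_- .
\]
Integrating in $v$ gives $|\partial^{\leq4}\wt b|\lesssim A_1w_-$.

\emph{Step 4: $\chi,\chib,\omega,\omb$.} Subtract the reference equations from \eqref{low1}, and apply $\partial^\alpha$ with $|\alpha|\leq3$. The terms that arise are of two kinds.

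Terms of the first kind have a factor $O(\lambda^2)$. This factor is $\Omega^2$, $\Omega_0^2$, or a derivative of order $\geq0$ of $\chi_0$, $\chib_0$, $b_0$ or $\omega_0+\kappa$. They contain at least one difference, with at most five derivatives, and at most two factors that are not known to be bounded. By \eqref{i1}--\eqref{i3} and Step 3 they are $O(A_1\lambda^2e^{8\delta t}w(x))$. This is $O(A_1\lambda\min\{w_+,w_-\})$.

Terms of the second kind come from $\wt\chi*(\wt\chib,\no\wt b)$ and from $[\partial^\alpha,\no_{\wt b}](\wt\chi,\wt\omega)$. They are $O(\Lo(\Lo+A_1)w_+w_-)$. Altogether,
\[
|D_3\partial^\alpha(\wt\chi,\wt\omega)|+|D_4\partial^\alpha(\wt\chib,\wt\omb)|\lesssim A_1\lambda\min\{w_+,w_-\}+\Lo(\Lo+A_1)w_+w_- .
\]
Along $\Lb$, the function $w_+$ is constant, while $w_-$ and $\lambda$ are integrable. The conjugate statement holds along $L$. Integrating from $\Sigma$ gives
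\[
\Lo\lesssim\ep+(\Lo+\ep)^{1-\vartheta}\ep^\vartheta+\ep_1\Lo .
\]
For small $\ep_1$, Young's inequality yields $\Lo\lesssim\ep$, and so $A_1\lesssim\ep$. The remaining bounds in \eqref{improved} follow from Step 3, since $\lambda e^{4\delta t}\leq\lambda^{1/2}$.
\end{proof}

\section{Elliptic estimates for $\chi,\chib,\eta,\etab$}

\begin{proposition}\label{elliptic}
Assume \eqref{BA}. Then $\|\wt P\|_N\leq\big(K+C(\lambda+\ep_1)\big)\|\wt\Psi\|_N$.
\end{proposition}

\begin{proof}
We have $D_a\tr\chi=\mu_a+\Gamma*\Gamma$ for $a=3,A$. The Codazzi equation \eqref{s5} and its trace give
\[
D_A\chi_{BC}-D_B\chi_{AC}=\Rs+\Gamma*\Gamma,\qquad\gamma^{AB}D_A\chi_{BC}=\mu_C+\Rs+\Gamma*\Gamma .
\]
Equation \eqref{s2} reads
\begin{equation}\label{D3chi}
D_3\chi_{AB}=2D_Ah_B+\Rs+\Gamma*\Gamma .
\end{equation}
Its antisymmetric part and its trace give
\[
D_Ah_B-D_Bh_A=\Rs+\Gamma*\Gamma,\qquad\gamma^{AB}D_Ah_B=\tfrac12\mu_3+\Rs+\Gamma*\Gamma .
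\]
The conjugate equations hold for $\chib$ and $\hb$. None of the right-hand sides contains $P$.

Let $\xi_B$ be a one-form on $S$ with values in a tensor bundle. Two integrations by parts give
\[
\int_S|\no\xi|^2\leq K\int_S\big(|\gamma^{AB}\no_A\xi_B|^2+|\no_A\xi_B-\no_B\xi_A|^2\big)+C\int_S|\xi|^2 .
\]
The constant $K$ depends only on the ellipticity of $\gamma$. The rank of the bundle enters only through curvature terms, which are included in $C$.

Apply this inequality to $\xi=\Omega\,\partial^\alpha\wt\psi$ with $|\alpha|\leq N$. Note that $\wt P=\Omega\no\wt\psi+(\Omega-\Omega_0)\no\psi_0$. By Lemma \ref{tame}, the commutators of $\partial^\alpha$ with $\Omega\no$ and $\Omega\gamma^{-1}\no$ contribute at most $C(\lambda+\ep_1)\|\wt\Psi\|_N$. The same is true of the terms containing $\psi_0$ and of the last integral. The differences of the right-hand sides above are bounded by the same lemma.
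\end{proof}

\section{Estimates for the Vlasov matter}

\subsection{The commutation vector fields}

Write $\nabla=\nabla'+\Pi$, where $\nabla'$ is the direct sum of the connections induced on $TS$ and on its normal bundle. Then $\nabla'$ is metric, and it preserves $TS$, $\mathbb Re_3$ and $\mathbb Re_4$. By \eqref{table},
\begin{equation}\label{Pi}
\begin{gathered}
\Omega\Pi_pe_4=\chi\ps+2p^3h^\sharp,\qquad\Omega\Pi_pe_3=\chib\ps+2p^4\hb^\sharp,\\
\Omega\Pi_pY=\big(\tfrac12\chi(\ps,Y)+p^3h(Y)\big)e_3+\big(\tfrac12\chib(\ps,Y)+p^4\hb(Y)\big)e_4\qquad(Y\in TS).
\end{gathered}
\end{equation}
Two facts will be important. First, $\Pi_pp$ contains neither $(p^3)^2$ nor $(p^4)^2$. Second, the curvature $R'$ of $\nabla'$ is block diagonal, and $\Omega^2R'=\Rs+\Gamma*\Gamma$ by the Gauss and Ricci equations.

Let $\Hor$ and $\Hor'$ be the horizontal lifts of $\nabla$ and $\nabla'$. Both are tangent to $\mathcal P$. Let $\Ver$ be the vertical lift, so that $\Hor'(Y)=\Hor(Y)+\Ver(\Pi_Yp)$.

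\begin{lemma}\label{comm}
For every vector field $Y$ on spacetime,
\begin{align}
[X,\Hor(Y)]&=\Hor(\nabla_pY)-\Ver(R(p,Y)p),\label{c1}\\
[X,\Hor'(Y)]&=\Hor'(\nabla_pY-\Pi_Yp)-\Ver(R'(p,Y)p)+\Ver((\nabla'_Y\Pi)_pp).\label{c2}
\end{align}
\end{lemma}

\begin{proof}
In a local frame, $X=p^a\Hor'(e_a)-\Ver(\Pi_pp)$. By the definition of curvature,
\[
[\Hor'(e_a),\Hor'(Y)]=\Hor'([e_a,Y])-\Ver(R'(e_a,Y)p).
\]
We also have $\Hor'(Y)p^a=-p^c(\nabla'_Ye_c)^a$ and $[e_a,Y]+\nabla'_Ye_a=\nabla_aY-\Pi_Ye_a$. These give the first two terms of \eqref{c2}. The last term is $[\Hor'(Y),\Ver(\Pi_pp)]$. The same computation with $\Pi=0$ gives \eqref{c1}.
\end{proof}

Put $H_a=\Omega\Hor(e_a)$ and $H'_a=\Omega\Hor'(e_a)$, and define
\[
G_a=\frac{H_af}{p^0}\quad(a=3,4,A),\qquad G'_A=H'_Af,\qquad F=(f,\ \partial_pf,\ G,\ G').
\]
We call an expression \emph{admissible} if it is linear in $F$, with coefficients that are polynomials in $\Gamma,\Rs,P$ whose own coefficients are symbols.

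\begin{proposition}\label{Feq}
$\Xs F$ is admissible.
\end{proposition}

\begin{proof}
We say that a quantity has \emph{order $j$} if it is $(p^0)^j$ times such a polynomial. The field $\Ver(Y)$ acts on $\mathcal P$ as $\qq^{-1}Y^1\partial_z+Y^B\partial_{\ps^B}$. Hence:
\begin{equation}\label{rule}
\begin{gathered}
(p^0)^{-1}\Ver(Y)f\ \text{ is admissible if the tangential part of $Y$}\\
\text{has order $1$ and its normal part has order $2$.}
\end{gathered}
\end{equation}
Since $H_a=D_a-\Ver(\Gamma*p)$, it follows that $D_af/p^0$ is admissible.

\emph{Momentum derivatives.} In \eqref{spray}, the coefficients of $\partial_p$ are symbols times $\Gamma$. A momentum derivative of $\dot u$, $\dot v$ or $\ps/p^0$ is a symbol divided by $p^0$. So $\Xs\partial_pf=[\Xs,\partial_p]f$ is admissible.

\emph{The functions $G_a$.} Use \eqref{c1} with $Y=\Omega e_a$. It gives
\[
\Xs(H_af)=\frac{\Gamma*p}{p^0}*Hf-\frac1{p^0}\Ver(\Rs(p,e_a)p)f .
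\]
After a further division by $p^0$, both terms are admissible, the second by \eqref{rule}. Moreover $\Xs p^0/p^0$ has order $0$. So $\Xs G_a$ is admissible.

\emph{The functions $G'_A$.} Use \eqref{c2} with $Y=\Omega e_A$, and multiply by $\Omega/p^0$. There are three terms to examine.

Since $R'$ is block diagonal, $\Omega^2R'(p,e_A)p$ has a tangential part of order $1$ and a normal part of order $2$. So \eqref{rule} applies to the curvature term.

The tensor $\Omega^2\nabla'_A\Pi$ has the form \eqref{Pi}, with $\psi$ replaced by $P+\Gamma*\Gamma$. Hence $\Omega^2(\nabla'_A\Pi)_pp$ has order $1$, and \eqref{rule} applies again.

It remains to treat the horizontal term. The tangential part of $\Omega(\nabla_pe_A-\Pi_Ap)$ has order $1$, and it contributes an admissible multiple of $G'$. So does the derivative of the factor $\Omega$ in $Y$. In the normal part, the terms containing $\chi$ and $\chib$ cancel by symmetry. What remains is
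\[
\hb_A\,\frac{p^4}{p^0}H'_4f+h_A\,\frac{p^3}{p^0}H'_3f .
\]
Now $p^4(H'_4-H_4)=\Ver\big(2p^3p^4\hb^\sharp+p^4\hb(\ps)e_4\big)$, to which \eqref{rule} applies. Finally, we use the Vlasov equation in the form
\begin{equation}\label{vl}
p^3H_3f+p^4H_4f+\ps^BH_Bf=0 .
\end{equation}
Together with $p^0=p^3+p^4$, it gives
\[
\frac{p^4}{p^0}H_4f=\frac{p^3p^4}{p^0}(G_4-G_3)-\frac{p^4}{p^0}\,\ps^BG_B,
\]
which is admissible. The term with $H_3'$ is the conjugate of this one.
\end{proof}

\subsection{Top-order control of $f$}

By Proposition \ref{flow} and the Vlasov equation, which expresses $\partial_tf$ through $\partial f$, we have
\begin{equation}\label{Fsmall}
|\partial^{\leq1}F|\lesssim\ep\leq\ep_1 .
\end{equation}
For $G'$ we use here that $\nabla'$ is block diagonal, so that $H'_A-D_A$ is a symbol times $\Gamma\,\partial_p$.

\begin{proposition}\label{Fenergy}
Assume \eqref{BA}. If $\nu$ is small in terms of $N$, then
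\[
\frac d{dt}\|F\|_N^2\leq\big(K+C(\lambda+\ep_1)\big)\|F\|_N^2+C\ep_1\|F\|_N\|\wt\Psi\|_N .
\]
\end{proposition}

\begin{proof}
Write the equation of Proposition \ref{Feq} as $\Xs F=\mathcal CF$. Let $\Xs_\infty$ and $\mathcal C_\infty$ be the values of $\Xs$ and $\mathcal C$ at $(\lambda,\Psi,P)=(0,\Psi_\infty,0)$. Thus
\[
\Xs_\infty=\partial_t+\frac q{(m^2+q^2+|\ps|^2_{\gamma_\infty})^{1/2}}\,\partial_x+\kappa\tanh z\,\partial_z .
\]
Both $\Xs_\infty$ and $\mathcal C_\infty$ commute with $\partial_x$ and $\no$. For $|\alpha|\leq N$ we therefore have
\[
\Xs\partial^\alpha F+j_z(\alpha)\kappa\sech^2z\;\partial^\alpha F=\mathcal C_\infty\partial^\alpha F+\mathrm I_\alpha+\mathrm{II}_\alpha .
\]
The term $\mathrm I_\alpha$ collects the remaining commutators with $\Xs_\infty$ and $\mathcal C_\infty$. It is a sum, with bounded coefficients, of derivatives $\partial^\beta F$ with $|\beta|\leq|\alpha|$ and $j(\beta)<j(\alpha)$. Its contribution to the weighted norm is at most $C_N\nu\|F\|_N$, where $C_N$ does not depend on $\nu$. We fix $\nu$ so that $C_N\nu\leq1$.

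The other term is
\[
\mathrm{II}_\alpha=[\Xs-\Xs_\infty,\partial^\alpha]F+\partial^\alpha\big((\mathcal C-\mathcal C_\infty)F\big).
\]
Its coefficients are $O(\lambda)$ in $C^N$ for the reference solution. By \eqref{small}, \eqref{Fsmall} and \eqref{moser},
\[
\|\mathrm{II}_\alpha\|_0\leq C(\lambda+\ep_1)\|F\|_N+C\ep_1\big(\|\wt\Psi\|_N+\|\wt P\|_N\big).
\]
We bound $\wt P$ by Proposition \ref{elliptic}.

Now multiply by $\nu^{2j(\alpha)}\partial^\alpha F$, integrate and sum. The term containing $j_z(\alpha)$ has a good sign, and we discard it. The norm of $\mathcal C_\infty$, and the divergence of $\Xs$ for the weighted measure, are bounded by $K$. The terms on the lateral boundary have a good sign, because $|\dot x|\leq1$ and the endpoints of the slice move inwards with speed one.
\end{proof}

\subsection{Estimating the energy-momentum tensor}

\begin{lemma}\label{moments}
Assume \eqref{BA}. Let $\mathcal S$ be a component of $\Ts$, a component of $\Omega^3\nabla\tr T$, or a component $\Omega^3\nabla_aT_{bc}$ with $(a,b,c)\neq(3,3,3),(4,4,4)$. Then
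\[
|\mathcal S|\lesssim\ep_1,\qquad\|\mathcal S\|_N\leq C\big(\|F\|_N+\ep_1\|\wt\Psi\|_N\big).
\]
\end{lemma}

\begin{proof}
Call an integral $\Omega^2\int(p^0)^2\,\mathfrak a\,F\,d\varpi$, with $\mathfrak a$ a symbol, a \emph{moment}. The measure $\Omega^2(p^0)^2d\varpi$ equals $\lambda\,dq\,d\ps$ times $e^{2\varphi}\lambda\qq$ times a symbol, and $\lambda\qq\lesssim1$ on $\supp f$. So moments obey the stated bounds, by Cauchy--Schwarz, \eqref{Fsmall} and \eqref{moser}. The same holds for products of moments with $\Gamma$.

The components of $\Ts$ are moments. Since both connections are metric, their parallel transports preserve $d\varpi$. Thus
\[
\Omega^3\nabla_aT_{bc}=\Omega^2\int p_bp_c\,H_af\,d\varpi,\qquad\Omega^3\nabla'_AT_{bc}=\Omega^2\int p_bp_c\,G'_A\,d\varpi .
\]
The second integral is a moment, and $\Omega^3(\nabla-\nabla')T=\Gamma*\Ts$. This settles the case $a=A$. If $(b,c)\neq(3,3),(4,4)$, then $p_bp_c/p^0$ is a symbol, and the first integral is a moment. This also covers $\nabla\tr T$. For $(a,b,c)=(3,4,4)$, equation \eqref{vl} gives
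\[
p_4p_4H_3f=4(p^3)^2H_3f=-4p^0\big(p^3p^4G_4+p^3\ps^BG_B\big),
\]
and we again have a moment. The case $(4,3,3)$ is the conjugate one.
\end{proof}

\section{Energy estimates for the curvature: completion of the proof of the stability theorem}\label{energy}

\subsection{The top-order estimate}

\begin{proposition}\label{topprop}
There is $K$, depending only on $g_0,m,\Theta$, with the following property. For every $N$, if \eqref{BA} holds with $\ep_1$ small in terms of $N$, then \eqref{top} holds.
\end{proposition}

\begin{proof}
We first complete \eqref{Weq} to a system for $\Psi$. On scalars,
\[
[D_4,D_A]=\omega D_A,\qquad[D_4,D_3]=2(\hb-h)^AD_A,\qquad[D_3,D_A]=\omb D_A-(\no_Ab^B)D_B .
\]
Apply $D_a$ to \eqref{ray}, and use \eqref{D3chi} when $a=3$. We obtain
\begin{equation}\label{mueq}
D_4\mu_a=\Gamma*(\mu,P,\Rs,\Ts,\Gamma*\Gamma)-\Omega^3\nabla_aT_{44},\qquad a=3,A,
\end{equation}
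and the conjugate equation for $\mub$. Lemma \ref{moments} covers the matter terms.

For the curvature we use the Bianchi identities
\[
\nabla_{[a}R_{bc]de}=0,\qquad\nabla^aR_{abcd}=\pm(\nabla_c\Ric_{db}-\nabla_d\Ric_{cb}).
\]
The right-hand side is antisymmetric in $c,d$. By \eqref{ric}, it therefore involves only the components covered by Lemma \ref{moments}.

Let $i,j$ range over $1,A$, and put $E_j=\Rs_{0j\cdot\cdot}$ and $B_{ij}=\Rs_{ij\cdot\cdot}$. The last two indices play no role in what follows. Multiplying the Bianchi identities by $\Omega^3$ gives
\begin{equation}\label{maxwell}
D_0B_{ij}-D_iE_j+D_jE_i=\Gamma*\Rs,\qquad D_0E_j-D^iB_{ij}=\Gamma*\Rs+\mathcal S .
\end{equation}
Here $D_0=\partial_t+\frac12\no_b$ and $D_1=\partial_x-\frac12\no_b$, and the index $i$ is raised with $1\oplus\gamma$. This is a system of Maxwell type. It is symmetric hyperbolic with energy density $|E|^2+\frac12|B|^2$. Its flux in the $x$-direction is $2B_{1j}E^j$, which is bounded by the energy density.

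Equations \eqref{Weq}, \eqref{mueq} and \eqref{maxwell} thus form a symmetric hyperbolic system
\[
\partial_t\Psi+\mathfrak A\,\partial_x\Psi+\mathfrak B^A\no_A\Psi=\mathcal F+\mathcal S' .
\]
The matrix $\mathfrak A$ is constant, with speeds at most one. Every entry of $\mathfrak B$ has a factor $b$ or $\Omega$. The term $\mathcal F$ is as in Lemma \ref{tame}, and $\mathcal S'$ obeys the bounds of Lemma \ref{moments}.

Subtract the reference equation and apply $\partial^\alpha$, $|\alpha|\leq N$. The commutator with $\mathfrak B\no$ is bounded by $C(\lambda+\ep_1)\|\wt\Psi\|_N$, by Lemma \ref{tame}. The term $\wt{\mathfrak B}\no\Psi_0$ obeys the same bound, since $\no\Psi_0=O(\lambda)$ in all entries except $\varphi$, whose equation has no angular part. For $\wt{\mathcal F}$ we use Lemma \ref{tame} and Proposition \ref{elliptic}.

Let $\mathcal E_1$ be the energy of the system, summed over $\alpha$, with the weight $e^{-2\kappa|x-x'|}$. We measure the indices of $\partial^\alpha$ with $\gamma_\infty$. Then $\mathcal E_1$ is comparable to $\|\wt\Psi\|_N^2$, with constants independent of $N$. The first derivatives of the symmetrizer and of $\mathfrak B$ are bounded by $K$, and the lateral boundary terms have a good sign. Hence
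\[
\frac d{dt}\mathcal E_1\leq\big(K+C(\lambda+\ep_1)\big)\mathcal E_1+C_1\,\mathcal E_1^{1/2}\|F\|_N ,
\]
where $C_1$ depends on $N$.

Set $\mathcal E=\mathcal E_1+C_1^2\|F\|_N^2$. In Proposition \ref{Fenergy}, the coupling to $\wt\Psi$ has the small factor $\ep_1$. Adding the two inequalities therefore gives
\begin{equation}\label{gron}
\frac d{dt}\mathcal E\leq\big(K+C(\lambda+\ep_1)\big)\mathcal E,
\end{equation}
with a new $K$ that is still independent of $N$. Choose $\ep_1$ so that $C\ep_1\leq1$. Since $\lambda$ is integrable, $\mathcal E(t)\leq Ce^{(K+1)t}\mathcal E(0)$. Finally, Lemma \ref{algebraic}, \eqref{size} and \eqref{weight} give $\mathcal E(0)\lesssim\ep^2w(x')^2$.
\end{proof}

\subsection{Existence up to the horizon}

We use the standard local theory \cite{CB,Rin}; see also the statement in \cite{SSW}, which includes $m=0$. It applies to smooth data whose momentum support is locally compact and, if $m=0$, locally bounded away from $p=0$. Such data have a smooth local solution of the reduced system in wave gauge. This solution satisfies \eqref{EV} in the domain of dependence of the set where the constraints hold, and it is geometrically unique there. Data satisfying the constraints have a unique maximal globally hyperbolic development.

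\begin{proof}[Proof of Theorem \ref{main}(a)]
Take $K$ from Proposition \ref{topprop}, and choose $N$ as Proposition \ref{lowprop} requires. Then choose $\nu$ and $\ep_1$. Finally, choose $\ep_0$ so small that \eqref{improved} implies \eqref{BA} with $\ep_1/2$ in place of $\ep_1$.

Fix $J$. The set of $t_*\leq(|J|-1)/2$ for which a smooth solution satisfying \eqref{BA} exists on $\D_{J,t_*}$ contains a neighbourhood of $0$. We show that it is closed and open.

Suppose that the solution exists and satisfies \eqref{BA} for $t<t_*$. Inequality \eqref{gron} holds at every order of differentiation, with constants depending on the order, and its derivation uses only \eqref{BA}. So all derivatives $\partial^\alpha\Psi$ and $\partial^\alpha F$ are bounded for $t<t_*$. By the equations, so are all time derivatives. The solution therefore extends smoothly to $t=t_*$.

Next suppose that the solution is smooth on $\D_{J,t_*}$. Extend the data on the top slice smoothly to a slightly longer cylinder, without imposing the constraints on the added part. By Proposition \ref{momenta}, the local theory applies. The functions $u,v,\theta$ solve first-order equations, so they continue smoothly for a short time. Both $u$ and $v$ are nondecreasing along future-directed causal curves. Hence the added part of $\D_{J,t_*+\tau}$ lies in the domain of dependence of the top slice, and \eqref{EV} holds there. The two pieces join smoothly, since the equations determine all time derivatives on the slice. By Propositions \ref{topprop} and \ref{lowprop}, \eqref{BA} persists for small $\tau$.

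Exhausting $\D$ gives a globally hyperbolic development that satisfies \eqref{improved} and \eqref{metricbound}. To see that it is maximal, suppose that a timelike curve leaves $\D$ at a point $o$ of a larger development. Along this curve, either $t\to\infty$ or $x-t\to x_0$. The null generators through its points meet $\Sigma$ at $x\pm t$. So $J^-(o)\cap\Sigma$ is not compact, which is impossible.
\end{proof}

\subsection{The continuous extension}

\begin{proof}[Proof of Theorem \ref{main}(b)]
We have $-4\Omega^2du\,dv=-\kappa^{-2}e^{2\varphi}dU\,dV$. By \eqref{improved},
\begin{equation}\label{dv}
|\partial_v(\varphi,\gamma)|\lesssim w_++\lambda^2,\qquad|\partial^{\leq1}\partial_vb|\lesssim\lambda .
\end{equation}
So $\varphi,\gamma,b$ converge as $v\to\infty$, locally uniformly in $u$. This gives the extension to $\{V=0,\ U<0\}$ with $\theta'=\theta$, and it proves the claim when $I\neq\mathbb R$. Now let $I=\mathbb R$.

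\emph{Step 1: a bound for $\zeta$.} By Proposition \ref{momenta}(iii), we have $f\lesssim\ep w_-E^{-2\delta/\kappa}$ on $\supp f$, where $E=\Omega p^4\lesssim1$. Since $g(p,\Lb)=-2E$ and $d\varpi=d\ps\,dE/E$,
\[
|T(\Lb,\cdot)|_{TS}|\lesssim\ep w_-\int_0^CE^{-1/5}\,dE\lesssim\ep w_- .
\]
The second equation of \eqref{low2}, with $\eta=2\ns\varphi-\etab$, now gives
\begin{equation}\label{etab}
|D_3\etab|\lesssim(w_-+\lambda^2)(1+|\etab|).
\end{equation}
Thus $\etab$ and $\zeta=\ns\varphi-\etab$ are bounded on $\D$.

\emph{Step 2: new angular coordinates.} Let $v_*(u)=2\langle u\rangle$ and $\beta(u,\theta)=b(u,v_*(u),\theta)$. Let $\Phi_u$ be the flow of the $u$-dependent field $\beta$, with $\Phi_0=\mathrm{id}$. Since $|\no^{\leq3}\beta|\lesssim w_-+e^{-2\kappa\langle u\rangle}$ is integrable in $u$, the maps $\Phi_u$ converge in $C^2$ to a diffeomorphism as $u\to\infty$. Put $\theta=\Phi_u(\theta')$, and denote pullback by a prime. The metric keeps the form \eqref{metric}, with coefficients $\varphi'$, $\gamma'$ and $b'=\Phi_u^*(b-\beta)$.

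By \eqref{dv}, on each set $\{v\geq v_0\}$ we have $|\no^{\leq1}(b-\beta)|\lesssim_{v_0}e^{-\kappa u}$. Since $\Lb=\partial_u+b'$ in the new coordinates, it follows that
\[
|\partial_u(\varphi',\gamma')|\lesssim_{v_0}w_-+e^{-\kappa u}
\]
there. Together with \eqref{dv}, this shows that $\varphi'$ and $\gamma'$ extend continuously to $\{UV=0\}$, including $U=V=0$. The limit of $\gamma'$ is positive definite. Since $\varphi'$ is bounded in $C^2(S)$, its angular gradient also extends continuously.

For $v$ in a compact set, \eqref{etab} and \eqref{improved} give $|\partial_u\etab'|\lesssim w_-+e^{-(\kappa-4\delta)u}$ as $u\to\infty$. So $\zeta'$ extends continuously to $\{U=0,\ V<0\}$.

\emph{Step 3: the shift.} We have $b'du=b'\,dU/(2\kappa|U|)$ and
\[
\frac{b'}{|U|}=-\frac2\kappa\int_{V_*(U)}^Ve^{2\varphi'}\zeta'^{\,\sharp}\,dV',\qquad V_*=-e^{-2\kappa v_*}.
\]
The integrand is bounded, and it is continuous for $U\leq0$ and $V'<0$. By dominated convergence, $b'/|U|$ is continuous up to $\{UV=0\}$.

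All coefficients of $g$ in $(U,V,\theta')$ are therefore continuous up to the horizon, and $g$ is Lorentzian there. Composing them with $(U,V)\mapsto(\min\{U,0\},\min\{V,0\})$ extends $g$ beyond it.
\end{proof}

\section{Dynamical formation of a weak null singularity}

Constants in this section may depend on the solution. We use the identities
\begin{equation}\label{ids}
T(L,L)=4\int f\,(\Omega p^3)^2\,d\varpi,\qquad\partial_V\log\det\gamma=\frac{\tr\chi}{\kappa|V|}=\frac{|U|e^{2\varphi}}\kappa\,\Omega^{-2}\tr\chi .
\end{equation}
By \eqref{ray}, on each generator of $\{u=\mathrm{const}\}$,
\begin{equation}\label{rayint}
-\Omega^{-2}\tr\chi(u,v,\theta)\geq-C+\int_{-u}^v\Omega^{-2}T(L,L)\,dv' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sing}(a)]
Consider the particles counted by $\mathcal N_j$. We have $\partial_x=\Omega e_1+\frac12b$, so
\[
p_x:=g(p,\partial_x)=\Omega q+\tfrac12\gamma(b,\ps),\qquad\dot p_x=\frac\Omega{2p^0}(\partial_xg)(p,p).
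\]
Fix a large time $t_1$. On $0\leq t\leq t_1$, the quantities $\partial_xg$ and $\wt b$ tend to zero as $x\to\infty$. Also $b_0=O(\lambda^2)$. Hence, for $t_1$ large and then $j$ large, these particles satisfy $\Omega p^3\geq-\Omega q\geq c_0/2$ at time $t_1$.

If $t_1$ is large enough, \eqref{ode} gives $\Omega p^3\geq c_0/4$ at all later times. Then $\dot v\lesssim\lambda^2$, so $v$ stays in an interval $[j/2,v_j]$ with $v_j=j/2+C$.

Fix $u$. For large $j$, all these particles cross the cone $\{u=\mathrm{const}\}$ after time $t_1$, with $v$ in that interval. By Liouville's theorem, their flux through the cone equals their number:
\[
2\int_{j/2}^{v_j}\int_S\int f\,\Omega p^3\,d\varpi\,dA_\gamma\,dv=\mathcal N_j ,
\]
where the inner integral is restricted to these particles. Hence $\int_{j/2}^{v_j}\int_ST(L,L)\gtrsim\mathcal N_j$. On this interval $\Omega^{-2}\approx e^{\kappa j}$. So \eqref{rayint} gives
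\[
\int_S\big(-\Omega^{-2}\tr\chi\big)\,d\theta\geq c\,e^{\kappa j}\mathcal N_j-C\qquad\text{for all }v\geq v_j .
\]
The range $v\geq v_j$ has $V$-length comparable to $e^{-\kappa j}$. Take a sequence of $j$ along which $e^{\kappa j/2}\mathcal N_j$ is bounded below. By \eqref{ids} and Cauchy--Schwarz,
\[
\int_{\{v\geq v_j\}}|\partial_V\log\det\gamma|^2\,dV\,d\theta\gtrsim e^{\kappa j}\mathcal N_j^2\gtrsim1 .
\]
These tails do not tend to zero, so the integral diverges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}(b)]
At any point of $\D$, let $\mathcal I$ be the set of momenta with $|\ps|\leq1$ and $1\leq\Omega p^3\leq2$. Its $\varpi$-measure is comparable to $1$. On $\mathcal I$ we have $Q\approx1$, with constants depending only on $g_0$ and $m$. On $\Sigma$ we have $Q\approx p^0$.

By Proposition \ref{momenta}(i), the backward trajectories from $\mathcal I$ therefore reach $\Sigma$ in $\mathcal B_{\Theta_0}$, for some $\Theta_0=\Theta_0(g_0,m)$. By Proposition \ref{momenta}(iii), they reach it at $x=2v+O(1)$. So \eqref{lower} gives
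\begin{equation}\label{flower}
f\gtrsim w_+\quad\text{on }\mathcal I,\qquad T(L,L)\gtrsim w_+ ,
\end{equation}
and the conjugate bounds hold with $w_-$. Keeping only the last unit interval in \eqref{rayint} and in its conjugate, we obtain for $t\geq1$
\begin{equation}\label{expansions}
\tr\chi\leq C\lambda^2-c\,w_+,\qquad\tr\chib\leq C\lambda^2-c\,w_- .
\end{equation}

(i) For fixed $u$ we have $\lambda^2\approx|V|$ and $w_+\gtrsim e^{-2\delta v}=|V|^{1/10}$. So $\tr\chi\lesssim-w_+$ for large $v$. By \eqref{ids}, $\partial_V\log\det\gamma\lesssim-w_+/|V|\lesssim-|V|^{-9/10}$, which is not square integrable.

(ii) For $n=2$, the Hawking mass is
\[
m_H=\Big(\frac{\mathrm{Area}}{16\pi}\Big)^{1/2}\Big(1+\frac1{16\pi}\int_S\Omega^{-2}\tr\chi\,\tr\chib\;dA_\gamma\Big).
\]
The area is comparable to $1$. For fixed $u$ and large $v$, \eqref{expansions} gives $m_H\gtrsim\lambda^{-2}w_+w_-$, which tends to infinity.

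(iii) Let $p$ be the unit tangent of a future-inextendible timelike geodesic. Since $I=\mathbb R$, we have $t\to\infty$ along it. Proposition \ref{momenta}(i) shows that $|\ps|$ is bounded. At each point, $p^4\geq\frac12$ or $p^3\geq\frac12$. In the first case, every $p'\in\mathcal I$ satisfies
\[
-g(p,p')\geq2p^4p'^{\,3}-|\ps|\geq\Omega^{-1}-C .
\]
By \eqref{flower}, $T(p,p)\gtrsim\lambda^{-2}w_+$ for large $t$. In the second case the same holds with $w_-$.

Along the geodesic $|x\pm t|\leq C+2t$, so $T(p,p)\gtrsim e^{2(\kappa-\delta)t}$. On the other hand, $|\tr T|\lesssim1+t$. By \eqref{ric}, $\Ric(p,p)\to+\infty$.

Finally, suppose that a future-directed timelike curve first leaves $\D$ at a point $o$ of a $C^2$ extension. Join a slightly earlier point of the curve to $o$ by a timelike geodesic in a convex neighbourhood of $o$. The initial part of this geodesic is future-inextendible in $\D$, and $\Ric(p,p)$ is bounded along it. This is a contradiction.
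\end{proof}

\end{document}
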